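\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Exponential growth of the vorticity gradient]{\bf Exponential growth of the vorticity gradient \\ in smooth Euler flows without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vorticity gradient of a smooth finite-energy Euler flow in $\R^3$, axisymmetric and without swirl, can grow exponentially for all times. This happens for all smooth nonnegative data near Hill's spherical vortex which satisfy a mild condition on the axis. Every $H^s$ norm of the velocity with $s>\frac32$ then grows exponentially as well. In the plane we come within a vanishing factor in the exponent: some smooth finite-energy flow has vorticity gradient at least $\exp(t/\log^2t)$ for all large $t$, and a generic one exceeds any given subexponential rate along a sequence of times. In both cases the equation near a traveling wave is split into a transport part with hyperbolic stagnation points and a nonlocal part, and the latter is shown to remain negligible after the gradient has become exponentially large.
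\end{abstract}

\maketitle

\section{Introduction}

The incompressible Euler equations reduce to the transport of a scalar in two classical settings. In $\R^3$, with coordinates $x=(x',z)$ and $r=|x'|$, an axisymmetric flow without swirl has vorticity $\omega=r\xi e_\theta$, where
\begin{equation}\label{axi}
\xi_t+u\cdot\nabla\xi=0,\qquad u(x)=\B\xi(x):=\frac1{4\pi}\int_{\R^3}\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy.
\end{equation}
In $\R^2$, the scalar vorticity satisfies
\begin{equation}\label{plane}
\omega_t+u\cdot\nabla\omega=0,\qquad u=\B\omega:=(\partial_2,-\partial_1)(-\Delta)^{-1}\omega.
\end{equation}
Smooth solutions of \eqref{axi} and \eqref{plane} exist for all times \cite{MB,UY}. How fast their derivatives can grow is an old question, see \cite{DE,Yud}. For \eqref{plane} the gradient of $\omega$ grows at most double exponentially. This rate is attained at a solid boundary, in the disc \cite{KS} and in the half-plane \cite{Z2}, and also for axisymmetric flows in a ball \cite{Do}.

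Without a boundary, even exponential growth of $\nabla\omega$ for smooth data has been an open problem. The best lower bounds known to us are the following. On the torus, Denisov \cite{De1} obtained superlinear growth. Zlato\v{s} \cite{Z1} obtained exponential growth of $\nabla\omega$ for vorticity of class $C^{1,\alpha}$ with $\alpha<1$, and of $\nabla^2\omega$ for smooth vorticity. Faster growth on finite time intervals was found in \cite{De2} for data with a large initial gradient. In the plane, linear growth is due to Choi and Jeong \cite{CJ1}, and superlinear growth to Jeong, Yao and Zhou \cite{JYZ}. For \eqref{axi} in $\R^3$, the lower bounds are algebraic in time, both near Hill's spherical vortex \cite{CJ2} and for colliding rings \cite{CJ3}. Unbounded growth for generic data, conjectured by Yudovich \cite{Yud}, is studied in \cite{AS,DEJ}, see also \cite{Koch}.

Linear theory predicts much more. If a steady planar flow has a hyperbolic stagnation point, then the essential spectrum of the linearized operator in a Sobolev space is a vertical strip \cite{SL}. Such points also drive the linear instability of Hill's vortex \cite{MM}. However, orbital stability theorems do not control the Lipschitz norm of the velocity. The small scales created near a stagnation point could therefore destroy its hyperbolicity.

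Our purpose is to prove that \emph{the exponential growth predicted by the strip takes place for all times in the nonlinear equation \eqref{axi}, for smooth and compactly supported vorticity}. This settles the problem for axisymmetric flows without swirl. For \eqref{plane}, we prove that \emph{no subexponential bound is valid for smooth solutions of finite energy}.

The plan of the proofs comes from the work of Geyer and Pelinovsky \cite{GP} on peaked waves of the reduced Ostrovsky equations. They truncate the linearized operator to its transport part, a multiple of $\partial_z[(1-z^2)\,\cdot\,]$ after scaling. The two stagnation points of this part produce a strip of spectrum, and the nonlocal term is restored as a compact perturbation. The same transport operator appears on the axis of Hill's vortex, see Remark \ref{rem-strip}. What we need is a justification of the truncation for the nonlinear flow. For \eqref{axi}, it rests on the factor $r$ in $\omega=r\xi e_\theta$, which makes the nonlocal term small in the Lipschitz sense near the axis. For \eqref{plane}, it rests on the following general result, whose proof is deferred to the appendix. Let $Y$ be the space of functions in $L^{4/3}(\R^2)\cap L^4(\R^2)$ which are odd in $x_2$.

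\begin{theorem}\label{thm-abstract}
Let $\omega_*\in C_c^2(\R^2)$ be odd in $x_2$, and let $V=\B\omega_*-We_1$ satisfy $V\cdot\nabla\omega_*=0$ for some $W\in\R$. Define on $Y$
\[
A=A_0+K,\qquad A_0\zeta=-V\cdot\nabla\zeta,\qquad K\zeta=-\B\zeta\cdot\nabla\omega_*,
\]
and suppose that $A$ has no eigenvalue with positive real part. Then for every $\eta>0$ there are $C,\eps_0>0$ such that each solution $\omega(t,x)=(\omega_*+\zeta(t))(x-Wte_1)$ of \eqref{plane} with $\zeta(0)\in Y\cap C_c^1$ satisfies
\[
\|\zeta(t)\|_Y\le Ce^{\eta t}\|\zeta(0)\|_Y\quad\text{for all $t\ge0$ with }\ e^{\eta t}\|\zeta(0)\|_Y\le\eps_0.
\]
\end{theorem}

No bound on $\nabla\zeta$ enters this statement. The use of compactness to avoid the loss of a derivative in this context goes back to Lin \cite{Lin}.

In the plane we do not reach a positive exponential rate for a single solution. Our planar data are built from infinitely many distant dipoles, so compactly supported planar vorticity and the torus are not covered either.

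Section 2 introduces Hill's vortex and states the two main theorems. Sections 3 and 4 treat \eqref{axi} and \eqref{plane}, respectively.

\section{Main results}

For $0<\alpha\le1$ we write $[\omega]_\alpha=\sup_{x\ne y}|\omega(x)-\omega(y)|/|x-y|^\alpha$, so that $[\omega]_1=\|\nabla\omega\|_{L^\infty}$.

Hill's vortex is the solution $\xi_H(x-W_Hte_z)$ of \eqref{axi}, where $\xi_H$ is the indicator function of the unit ball and $W_H=\frac2{15}$. Its velocity in the traveling frame, $V=\B\xi_H-W_He_z$, is the Lipschitz field with components
\begin{equation}\label{hill}
(V_r,V_z)=\begin{cases}
\frac15\big(rz,\ 1-2r^2-z^2\big), & |x|\le1,\\[1mm]
\Big(\dfrac{rz}{5|x|^5},\ \dfrac2{15}\big(|x|^{-3}-1\big)-\dfrac{r^2}{5|x|^5}\Big), & |x|\ge1.
\end{cases}
\end{equation}
The front pole $e_z$ is a hyperbolic stagnation point:
\begin{equation}\label{pole}
V(e_z)=0,\qquad \lim_{x\to e_z}\nabla V(x)=D:=\diag\big(\tfrac15,\tfrac15,-\tfrac25\big).
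\end{equation}

We use the orbital stability theorem of Choi \cite{Choi}. Set $\|\xi\|_*=\|\xi\|_{L^1}+\|\xi\|_{L^2}+\|r^2\xi\|_{L^1}$. For every $\eps>0$ there is $\delta_0>0$ such that, if $\xi_0\ge0$ is axisymmetric, $\xi_0$ and $r\xi_0$ are bounded, and $\|\xi_0-\xi_H\|_*\le\delta_0$, then the solution of \eqref{axi} satisfies
\begin{equation}\label{choi}
\inf_{s\in\R}\|\xi(t,\cdot+se_z)-\xi_H\|_*<\eps\qquad\text{for all }t\ge0.
\end{equation}

For \eqref{plane}, let $\X$ be the Fr\'echet space of divergence-free vector fields in $\bigcap_{k\ge0}H^k(\R^2)$. It is invariant under the Euler flow. We can now state our results.

\begin{theorem}\label{thm-hill}
For every $M\ge1$ and $\mu\in(0,\frac25)$ there is $\delta>0$ with the following property. Let $\xi_0\in C_c^\infty(\R^3)$ be axisymmetric, with
\begin{equation}\label{data}
0\le\xi_0\le M,\qquad \int_{\R^3}(1+r^2)|\xi_0-\xi_H|\,dx\le\delta,
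\end{equation}
and suppose that $\xi_0$ is not identically zero on the half-axis $\{r=0,\ z\ge-\frac12\}$. Then for every $\alpha\in(0,1]$ and $s>\frac32$ there is $c>0$ such that the solution of \eqref{axi} satisfies
\begin{equation}\label{growth}
[\omega(t)]_\alpha\ge ce^{\alpha\mu t},\qquad \|u(t)\|_{H^s(\R^3)}\ge ce^{(s-\frac32)\mu t}\qquad\text{for all }t\ge0.
\end{equation}
In particular, $\|\nabla\omega(t)\|_{L^\infty}$ grows exponentially.
\end{theorem}

\begin{theorem}\label{thm-plane}
Consider \eqref{plane} with initial velocity $u_0\in\X$.
\begin{enumerate}
\item[(a)] There is $u_0\in\X$ such that $\|\nabla\omega(t)\|_{L^\infty}\ge\exp(t/\log^2t)$ for all large $t$.
\item[(b)] Let $\varphi\ge0$ be any function with $\varphi(t)/t\to0$ as $t\to\infty$. For all $u_0$ in a dense $G_\delta$ subset of $\X$,
\[
\limsup_{t\to\infty}e^{-\varphi(t)}[\omega(t)]_\alpha=\infty\qquad\text{for every }\alpha\in(0,1].
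\]
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm-hill} applies to every sufficiently fine mollification of $\xi_H$ by a nonnegative radial kernel. The condition on the half-axis defines an open and dense subset of the smooth data satisfying \eqref{data}. No reflection symmetry is imposed.
\end{remark}

\begin{remark}\label{rem-strip}
If the velocity in \eqref{axi} is replaced by $V$, then $w=\partial_z\xi$ solves $w_t=-\frac15\partial_z[(1-z^2)w]$ on the segment $\{r=0,\ |z|<1\}$. Up to scaling, this is the truncated problem of \cite{GP}, whose spectrum in $L^2$ is the strip $|\Real\sigma|\le\frac15$. The half-width $\frac15$ is the limit of the exponent in \eqref{growth} for $s=2$ as $\mu\to\frac25$.
\end{remark}

\begin{remark}
The number $\frac25$ cannot be improved on the axis. By \eqref{hill} and Lemma \ref{lem-frame} below, the velocity along the axis has Lipschitz constant at most $\frac25+\kappa$, where $\kappa\to0$ as $\delta\to0$. Hence $|\partial_z\xi(t)|\le\|\partial_z\xi_0\|_{L^\infty}e^{(2/5+\kappa)t}$ at $r=0$.
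\end{remark}

\section{Proof of Theorem \ref{thm-hill}}

The argument has four steps. Constants denoted by $C_M$ depend only on $M$.

\subsection*{Step 1: The nonlocal term near the axis}

Bounded vorticity gives in general only a log-Lipschitz velocity. That the logarithm disappears on the axis was observed by Do \cite{Do}. We need smallness of the Lipschitz constant and the size of the logarithm off the axis.

\begin{lemma}\label{lem-BS}
Let $\zeta$ be axisymmetric with $\|\zeta\|_{L^\infty}\le M$ and $\|\zeta\|_{L^1}\le\eps\le1$. If $x,y$ lie in the cylinder $\{r\le\rho\}$, where $0\le\rho\le1$, and $d=|x-y|\in(0,1]$, then
\[
|\B\zeta(x)|\le C_M\eps^{1/3},\qquad |\B\zeta(x)-\B\zeta(y)|\le C_M\,d\Big(\eps^{1/3}+\rho\log\frac2d\Big).
\]
\end{lemma}

\begin{proof}
Splitting the integral at $|w-x|=\eps^{1/3}$ gives
\begin{equation}\label{riesz}
\int_{\R^3}\frac{|\zeta(w)|}{|w-x|^j}\,dw\le C_M\eps^{1/3},\qquad j=1,2.
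\end{equation}
Put $\ell=\ell(w)=\min(|w-x|,|w-y|)$. The distance from $w$ to the axis is at most $\rho+\ell$, so the vorticity associated with $\zeta$ is bounded by $(\rho+\ell)|\zeta(w)|$. Together with \eqref{riesz}, this proves the first estimate. Next,
\[
\left|\frac{x-w}{|x-w|^3}-\frac{y-w}{|y-w|^3}\right|\le\frac{Cd}{\ell^2(\ell+d)},
\]
by the mean value theorem if $\ell\ge d$ and by the triangle inequality otherwise. Therefore
\[
|\B\zeta(x)-\B\zeta(y)|\le Cd\int\frac{|\zeta|}{\ell^2}\,dw+Cd\rho\int\frac{|\zeta|}{\ell^2(\ell+d)}\,dw.
\]
The first integral is bounded by \eqref{riesz}, applied at $x$ and at $y$. In the second one, the region $\ell\le1$ contributes at most $CM\log(2/d)$ and the region $\ell>1$ at most $\eps$.
\end{proof}

\subsection*{Step 2: Truncation in a moving frame}

We now turn the shifts in \eqref{choi} into a frame with almost constant speed. A related estimate on the shift appears in \cite{CJ2}.

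\begin{lemma}\label{lem-frame}
For every $\kappa>0$ there is $\delta>0$ such that the following holds under \eqref{data}. There is $\tau\in C^1([0,\infty))$ with $|\tau(0)|\le\kappa$ such that $\tilde\xi(t,x)=\xi(t,x+\tau(t)e_z)$ is transported by $U=V+v$, where
\begin{equation}\label{v-bound}
|v(t,x)|\le\kappa,\qquad |v(t,x)-v(t,y)|\le d\Big(\kappa+C_M\rho\log\frac2d\Big)
\end{equation}
for all $t\ge0$ and all $x,y,\rho,d$ as in Lemma \ref{lem-BS}.
\end{lemma}

\begin{proof}
Let $\eps>0$ be small. Since \eqref{data} gives $\|\xi_0-\xi_H\|_{L^2}^2\le M\delta$, we may apply \eqref{choi} when $\delta$ is small. This yields shifts $s(t)$ with $s(0)=0$ and $\|\xi(t,\cdot+s(t)e_z)-\xi_H\|_{L^1}\le\eps$.

Fix $\chi=z\chi_0$, where $\chi_0\in C_c^\infty(\{r<1\})$ is nonnegative, even in $z$, and positive at $e_z$. Then $\int\xi_H\chi=0$, and $\int\xi_H\partial_z\chi>0$ by the divergence theorem. Define
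\[
F(t,s)=\int\xi(t,x)\chi(x-se_z)\,dx,\qquad F_H(s)=\int\xi_H(x)\chi(x-se_z)\,dx.
\]
We have $F_H(0)=0$ and $F_H'<0$ on some interval $[-s_0,s_0]$. The function $F(t,s(t)+\cdot)$ is within $C\eps$ of $F_H$ in $C^1(\R)$. Hence $F(t,\cdot)$ has exactly one zero $\tau(t)$ within distance $s_0$ of $s(t)$. This zero is simple and $|\tau(t)-s(t)|\le C\eps$.

If $t'$ is close to $t$, then $\|\xi(t')-\xi(t)\|_{L^1}\le\eps$. The translates of $\xi_H$ by $s(t)e_z$ and $s(t')e_z$ then differ by at most $3\eps$ in $L^1$, so $|s(t')-s(t)|\le C\eps$. It follows that $\tau$ agrees near $t$ with the branch given by the implicit function theorem. Thus $\tau$ is $C^1$ and $\|\tilde\xi-\xi_H\|_{L^1}\le C\eps$. Also $|\tilde\xi-\xi_H|\le M$, because $0\le\tilde\xi\le M$.

The function $\tilde\xi$ is transported by $V+v$ with
\[
v=\B(\tilde\xi-\xi_H)+(W_H-\dot\tau)e_z.
\]
We differentiate the identity $\int\tilde\xi\chi=0$ in time and use $\int\xi_HV\cdot\nab\chi=0$, which holds because Hill's vortex is steady in its frame. This gives
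\[
(\dot\tau-W_H)\int\tilde\xi\,\partial_z\chi=\int(\tilde\xi-\xi_H)\,V\cdot\nabla\chi+\int\tilde\xi\,\B(\tilde\xi-\xi_H)\cdot\nabla\chi.
\]
By Lemma \ref{lem-BS}, $|\dot\tau-W_H|\le C_M\eps^{1/3}$. The same lemma now yields \eqref{v-bound} for small $\eps$.
\end{proof}

\subsection*{Step 3: Contraction at the front stagnation point}

Choose $\eta\in(0,\frac1{30})$ so that $\mu':=\frac25-5\eta>\mu$. By \eqref{pole}, there is $a\in(0,\frac14)$ such that
\begin{equation}\label{V-lin}
|V(x)-V(y)-D(x-y)|\le\eta|x-y|\qquad\text{for }x,y\in Q_a,
\end{equation}
where $Q_\rho:=\{r\le\rho,\ |z-1|\le a\}$. By \eqref{hill}, there is $c_a>0$ such that on the axis
\begin{equation}\label{V-axis}
V_z\ge c_a\ \text{ for }-\tfrac34\le z\le1-\tfrac a2,\qquad V_z\le-c_a\ \text{ for }z\ge1+\tfrac a2.
\end{equation}
We take $\kappa=\min(\eta a,c_a/2)$ and fix $\delta$ by Lemma \ref{lem-frame}. Note that $\delta$ depends only on $M$ and $\mu$.

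\begin{lemma}\label{lem-layer}
There are $m,C_0>0$ such that the following holds for all large $T$. On every line parallel to the axis and at distance $r\in(0,T^{-2})$ from it, there is a point where $\xi(T)\ge m$ and a point where $\xi(T)=0$, and these points are at most $h:=C_0e^{-\mu'T}$ apart.
\end{lemma}

\begin{proof}
We work with $\tilde\xi$ and with the particle trajectories of $U$. By assumption, there are two particles on the axis, starting in $z\ge-\frac34$, on which $\tilde\xi$ takes the values $2m>0$ and $0$. Since $\xi_0$ has compact support, we can choose the second one outside the support. By \eqref{v-bound} and \eqref{V-axis}, both lie in $|z-1|\le a/2$ at some time $T_0$. By continuity, they are at that time the centers of horizontal discs $\Sigma_1$ and $\Sigma_2$ with
\[
\tilde\xi(T_0)\ge m\ \text{ on }\Sigma_1,\qquad \tilde\xi(T_0)=0\ \text{ on }\Sigma_2.
\]

Let $T$ be large and $\rho=T^{-2}$, so that $\rho$ is smaller than $a$ and than the radii of the discs. Since $\rho\log(2e^T)\to0$, the bounds \eqref{v-bound} and \eqref{V-lin} give
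\begin{equation}\label{U-lin}
|U(t,x)-U(t,y)-D(x-y)|\le3\eta|x-y|\quad\text{if }x,y\in Q_\rho,\ \ |x-y|\ge e^{-T}.
\end{equation}
Comparing a point of $Q_\rho$ with its projection to the axis, where $U_r=0$, we also obtain
\begin{equation}\label{U-r}
U_r\ge\Big(\frac15-2\eta-C_Mr\log\frac2r\Big)r\ge\frac r{10}\qquad\text{in }Q_\rho.
\end{equation}
On the faces $z=1\pm a$ of $Q_\rho$ we have $\mp U_z\ge(\frac25-3\eta)a>0$. So particles can leave $Q_\rho$ only through $r=\rho$.

Fix a meridian half-plane, which is invariant under the flow, and let $i\in\{1,2\}$. Let $r_*\in(0,\rho]$ be the smallest radius at time $T_0$ of a particle of $\Sigma_i$ that reaches $r=\rho$ during $[T_0,T]$. Particles of smaller radius stay in $Q_\rho$ on $[T_0,T]$, and by continuity so does the particle of radius $r_*$. By \eqref{U-r}, the latter reaches $r=\rho$ exactly at time $T$. The intermediate value theorem shows that every $r\in(0,\rho)$ is the radius at time $T$ of a particle of $\Sigma_i$ that has stayed in $Q_\rho$.

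Take two such particles, one from each disc, with the same final radius $r$. Let $\Delta r(t)$ and $\Delta z(t)$ be the differences of their coordinates, so that $\Delta r(T)=0$. If $|\Delta z(T)|\le e^{-T}$, there is nothing more to prove. Otherwise, the conditions
\begin{equation}\label{cone}
|\Delta r|\le|\Delta z|,\qquad |\Delta z|\ge e^{-T}
\end{equation}
hold strictly at time $T$. Whenever they hold, \eqref{U-lin} and $3\sqrt2<5$ give
\[
\frac d{dt}|\Delta z|\le-\mu'|\Delta z|,\qquad\text{and}\qquad \frac d{dt}|\Delta r|\ge\Big(\frac15-5\eta\Big)|\Delta r|>0\ \text{ if }|\Delta r|=|\Delta z|.
\]
Hence \eqref{cone} persists backward in time down to $T_0$. Integration of the first inequality gives $|\Delta z(T)|\le2ae^{-\mu'(T-T_0)}$. Since $\tilde\xi$ is constant along trajectories, the lemma follows.
\end{proof}

\subsection*{Step 4: Lower bounds on the norms}

Lemma \ref{lem-layer} with $r=\frac12T^{-2}$ gives
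\begin{equation}\label{holder}
[\omega(T)]_\alpha\ge\tfrac12mT^{-2}h^{-\alpha}.
\end{equation}
For the Sobolev norms, let $0<|x'|<T^{-2}$ and $g(z)=\xi(T,x',z)$. Let $P_N$ be a smooth cutoff to frequencies of size at most $N$ in $z$. Bernstein's inequality and the Cauchy--Schwarz inequality give, for $s>\frac32$,
\[
\|\partial_zP_Ng\|_{L^\infty}\le C_1MN,\qquad \|g-P_Ng\|_{L^\infty}\le C_sN^{\frac32-s}\|g\|_{\dot H^{s-1}(\R)}.
\]
By Lemma \ref{lem-layer},
\[
m\le C_1MNh+2C_sN^{\frac32-s}\|g\|_{\dot H^{s-1}(\R)}.
\]
The choice $N=m/(2C_1Mh)$ yields $\|g\|_{\dot H^{s-1}(\R)}\ge ch^{\frac32-s}$. Therefore
\begin{equation}\label{sobolev}
\|u(T)\|_{H^s}^2\ge\big\||\partial_z|^{s-1}\omega(T)\big\|_{L^2}^2\ge c\,h^{3-2s}\int_{|x'|<T^{-2}}|x'|^2dx'\ge c\,T^{-8}h^{3-2s}.
\end{equation}
Since $\mu'>\mu$, the bounds \eqref{holder} and \eqref{sobolev} imply \eqref{growth} for large times. On bounded time intervals both norms are continuous and positive. Theorem \ref{thm-hill} is proved.

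\section{Proof of Theorem \ref{thm-plane}}

There is no analogue of Lemma \ref{lem-BS} in the plane. Instead we take a perturbation which is exponentially small in $T$, and use Theorem \ref{thm-abstract} to keep it so on $[0,T]$. This requires a traveling wave of high regularity with a hyperbolic stagnation point and without unstable eigenvalues. We again proceed in four steps.

\subsection*{Step 1: A regular traveling dipole}

Let $\Pi=\{x_2>0\}$, and let $H$ be the completion of $C_c^\infty(\Pi)$ in the norm $\|\psi\|_H=\|\nabla\psi\|_{L^2(\Pi)}$. The construction below is a variant of those in \cite{FB,Nor}. We include it because we need the inequality \eqref{second}.

\begin{lemma}\label{lem-dipole}
For every integer $p\ge4$ there are $W,N>0$ and $\omega_*\in C_c^{p-1}(\R^2)$, odd in $x_2$ and vanishing near $\{x_2=0\}$, with the following properties.
\begin{enumerate}
\item[(i)] In $\Pi$ we have $\omega_*=-\Delta\psi=f(\Psi)$ and $V:=\B\omega_*-We_1=(\partial_2\Psi,-\partial_1\Psi)$, where $\psi\in H$, $\Psi=\psi-W(1+x_2)$ and $f(s)=N^{-p}s_+^p$.
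\item[(ii)] For every complex-valued $\phi\in H$,
\begin{equation}\label{second}
\min_{c\in\mathbb C}\int_\Pi f'(\Psi)|\phi-c\Psi|^2dx\le\|\phi\|_H^2.
\end{equation}
\item[(iii)] There are $b\in\R$ and $\lambda>0$ with $V(b,0)=0$ and $\nabla V(b,0)=\diag(\lambda,-\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maximize on $H$ the functional
\[
J(\psi)=\|\Psi_+\|_{L^{p+1}(\Pi)}-\tfrac12\|\psi\|_H^2.
\]
Testing with a small nonnegative function, we fix $W>0$ so small that $\sup J>0$. If $\psi$ is Lipschitz with compact support in $\Pi$, then $\nabla\psi=\nabla\Psi_++We_2$ on $\{\Psi>0\}$ and $\int\partial_2\Psi_+=0$. Hence
\[
\|\nabla\Psi_+\|_{L^2}^2+W^2|\{\Psi>0\}|\le\|\psi\|_H^2.
\]
The Sobolev inequality $\|\Psi_+\|_{L^q}\le C_q|\{\Psi>0\}|^{1/q}\|\nabla\Psi_+\|_{L^2}$ then gives
\begin{equation}\label{Lq}
\|\Psi_+\|_{L^q}\le C\|\psi\|_H^{1+2/q},\qquad 1\le q<\infty.
\end{equation}
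By Fatou's lemma, \eqref{Lq} extends to $H$, and $J$ has the same supremum over $C_c^\infty(\Pi)$ as over $H$. Since $1+\frac2{p+1}<2$, the supremum is finite and maximizing sequences are bounded.

Taking positive parts and Steiner symmetrizing in $x_1$ does not decrease $J$. So there is a maximizing sequence $\psi_n\ge0$, even in $x_1$ and nonincreasing in $|x_1|$. The trace inequality on the line $x_2=1$ and scaling give
\[
\int_\R\psi_n^4\,dx_1\le Cx_2\|\psi_n\|_H^4.
\]
By Chebyshev's inequality and the symmetry, all the sets $\{\Psi_n>0\}$ lie in one set $\{|x_1|\le C(1+x_2)^{-3}\}$ of finite measure. Along a subsequence, $\psi_n\to\psi$ weakly in $H$ and almost everywhere. By \eqref{Lq} with $q=p+2$, we get $(\Psi_n)_+\to\Psi_+$ in $L^{p+1}$. Thus $\psi$ is a maximizer, and it has the same symmetry.

The Euler--Lagrange equation is $-\Delta\psi=f(\Psi)=:\omega_*$ with $N=\|\Psi_+\|_{L^{p+1}}>0$. Extend $\psi$ and $\omega_*$ as odd functions of $x_2$. By \eqref{Lq}, $\B\omega_*$ is continuous, vanishes at infinity and belongs to $L^4$. It coincides with $(\partial_2\psi,-\partial_1\psi)$, because the difference is harmonic and lies in $L^2+L^4$. Consequently $\psi\le Cx_2$ in $\Pi$, and $\psi=o(x_2)$ as $x_2\to\infty$. So $\{\Psi>0\}$ is bounded and stays away from $\{x_2=0\}$. Elliptic regularity gives $\omega_*\in C_c^{p-1}$, which proves (i).

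For real $\phi\in C_c^\infty(\Pi)$, the second variation of $\|\Psi_+\|_{L^{p+1}}$ equals
\[
\int f'(\Psi)\phi^2-\frac{\big(\int f'(\Psi)\Psi\phi\big)^2}{\int f'(\Psi)\Psi^2}=\min_{c\in\R}\int f'(\Psi)(\phi-c\Psi)^2.
\]
At a maximizer this is at most $\|\phi\|_H^2$. We obtain (ii) by density and by adding the inequalities for the real and imaginary parts.

For (iii), consider the velocity on the symmetry axis,
\[
a(x_1):=\partial_2\psi(x_1,0)=\frac1\pi\int_\Pi\frac{y_2\,\omega_*(y)}{(x_1-y_1)^2+y_2^2}\,dy.
\]
It is even and tends to zero at infinity. In $\Pi$, the function $\partial_1\omega_*$ is odd in $y_1$, nonnegative for $y_1<0$, and not identically zero. Hence, for $x_1<0$,
\[
a'(x_1)=\frac1\pi\int_{\Pi\cap\{y_1<0\}}\Big[\frac{y_2}{(x_1-y_1)^2+y_2^2}-\frac{y_2}{(x_1+y_1)^2+y_2^2}\Big]\partial_1\omega_*(y)\,dy>0.
\]
Since $\int_\Pi f(\Psi)\partial_2\Psi=0$, we have $W\int_\Pi\omega_*=\int_\Pi\omega_*\partial_2\psi$. The velocity induced by $\omega_*|_\Pi$ does not contribute to the last integral, because the Biot--Savart kernel is odd. The remaining part of $\partial_2\psi$ is
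\[
\frac1{2\pi}\int_\Pi\frac{(x_2+y_2)\,\omega_*(y)}{(x_1-y_1)^2+(x_2+y_2)^2}\,dy.
\]
This is one half of the Poisson extension of $a$, and so it is at most $a(0)/2$. Thus $a(0)\ge2W$, and $a(b)=W$ for some $b<0$. With $\lambda=a'(b)$, property (iii) follows from the reflection symmetry and from $\nabla\cdot V=0$.
\end{proof}

\subsection*{Step 2: Absence of unstable eigenvalues}

The next proof is a linear form of Arnold's energy--Casimir argument.

\begin{lemma}\label{lem-point}
For the dipole of Lemma \ref{lem-dipole}, the operator $A$ of Theorem \ref{thm-abstract} has no eigenvalue with positive real part.
\end{lemma}

\begin{proof}
Let $A\zeta=\sigma\zeta$ with $\zeta\in Y$ and $\Real\sigma>0$. Then
\begin{equation}\label{res}
\zeta=\int_0^\infty e^{-\sigma t}e^{tA_0}K\zeta\,dt.
\end{equation}
The support of $\omega_*$ is invariant under the flow of $V$, so $\zeta$ is bounded and compactly supported. Its stream function $\phi$ is therefore $C^1$ and belongs to $H$. In $\Pi$ we have $K\zeta=f'(\Psi)V\cdot\nabla\phi$.

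Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Pi,f'(\Psi)dx)$. The flow of $V$ acts unitarily on this space. Its generator $S=V\cdot\nabla$ is skew-adjoint, and $S\Psi=0$. By \eqref{res}, $\zeta=f'(\Psi)g$ with $g=(\sigma+S)^{-1}S\phi$, that is,
\begin{equation}\label{g-eq}
\sigma g=-S(g-\phi).
\end{equation}
Put $E=\|\phi\|_H^2=\langle g,\phi\rangle$. Pairing \eqref{g-eq} with $\Psi$ gives $\langle g,\Psi\rangle=0$. Pairing it with $g-\phi$ and taking real parts gives $\|g\|^2=E$. For the minimizing $c$ in \eqref{second}, we obtain
\[
\|g-\phi+c\Psi\|^2=E-2E+\|\phi-c\Psi\|^2\le0.
\]
Hence $g-\phi=-c\Psi$. Now \eqref{g-eq} yields $g=0$, and so $\zeta=0$.
\end{proof}

\subsection*{Step 3: Contraction at the rear stagnation point}

We record two standard facts. First, if $u$ is a finite-energy Euler flow and $w$ solves the Euler equations with a force $F$, then
\begin{equation}\label{L2}
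\|(u-w)(t)\|_{L^2}\le\Big(\|(u-w)(0)\|_{L^2}+\int_0^t\|F\|_{L^2}\Big)\exp\int_0^t\|\nabla w\|_{L^\infty}.
\end{equation}
Second, $[\curl w]_\alpha$ is lower semicontinuous under convergence of $w$ in $L^2_{\rm loc}$. By compactness in time, this has the following consequence.
\begin{enumerate}
\item[(S)] Let $I$ be a compact interval, $w\in C(I;L^2)$, and $[\curl w(t)]_\alpha>G$ on $I$. Then there are $R,\eps>0$ such that $[\curl\tilde w(t)]_\alpha>G$ on $I$ whenever $\sup_I\|\tilde w-w\|_{L^2(|x|<R)}\le\eps$.
\end{enumerate}

\begin{lemma}\label{lem-window}
Fix $\alpha\in(0,1]$. For every integer $k\ge3$ there are $C_k,\gamma_k,T_k>0$ with the following property. For each $T\ge T_k$ there is an Euler flow $w$ with $w(0)\in\X$ and
\[
\|w(0)\|_{H^k}\le C_k,\qquad [\curl w(t)]_\alpha>e^{\gamma_kT}\quad\text{for all }t\in[T/2,T].
\]
\end{lemma}

\begin{proof}
Take the dipole with $p=k+1$. Choose $d\in(0,1)$ so that $\omega_*=0$ and $|\nabla V-\diag(\lambda,-\lambda)|\le\lambda/4$ on the rectangle
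\[
Q=\{|x_1-b|\le d,\ 0\le x_2\le d\}.
\]
Fix $\zeta_0\in C_c^\infty(\R^2)$, odd in $x_2$, with $\zeta_0=x_2$ on $Q$. Let $\beta=\alpha\lambda/8$, and consider the solution with initial vorticity $\omega_*+e^{-\beta T}\zeta_0$. This vorticity has zero integral, so the initial velocity is bounded in $H^k$ uniformly in $T$.

In the traveling frame, the vorticity $\omega_*+\zeta$ is transported by $U=V+\B\zeta$, and $\zeta_t+U\cdot\nabla\zeta=K\zeta$. Let $T$ be large. By Lemma \ref{lem-point} and Theorem \ref{thm-abstract} with $\eta=\beta/2$, we have $\|\zeta\|_Y\le Ce^{-\beta T}e^{\beta t/2}$ on $[0,T]$. Since $\B$ and $K$ map $Y$ boundedly into $L^\infty$, integration along trajectories gives
\[
\|\zeta(t)\|_{Y}+\|\zeta(t)\|_{L^\infty}+\|\B\zeta(t)\|_{L^\infty}\le Ce^{-\beta T/2},\qquad 0\le t\le T.
\]
On the sides $x_1=b\pm d$ of $Q$ we have $\pm V_1>\lambda d/2$, and hence $\pm U_1>0$. The component $U_2$ vanishes at $x_2=0$. The usual log-Lipschitz bound on $\B\zeta$ therefore yields
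\begin{equation}\label{U2}
U_2\le\Big(-\frac{3\lambda}4+Ce^{-\beta T/2}\log\frac2{x_2}\Big)x_2<-\frac\lambda2x_2\qquad\text{in }Q\cap\{x_2\ge de^{-\lambda T/2}\}.
\end{equation}

Consider the particles that start on the top side of $Q$. They can leave $Q$ only through the left or the right side, and they do so transversally. Those whose first exit occurs before time $T$ through the left side, and through the right side, form two disjoint, nonempty, relatively open sets. The top side is connected, so some particle stays in $Q$ on $[0,T]$.

By \eqref{U2}, the height of this particle at time $t$ is at most $de^{-\lambda t/2}$. It carries the vorticity $de^{-\beta T}$, while the vorticity vanishes at $x_2=0$. For $t\in[T/2,T]$ we conclude that
\[
[\omega(t)]_\alpha\ge de^{-\beta T}e^{\alpha\lambda T/4}=de^{\beta T}.
\]
Take $\gamma_k=\beta/2$. By \eqref{L2} and (S), a sufficiently fine mollification of the initial velocity gives the required flow with data in $\X$.
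\end{proof}

\subsection*{Step 4: Superposition of distant dipoles}

Let $u$ and $w$ be Euler flows with data in $\X$, let $w_L=w(t,\cdot-Le_1)$, and let $u^L$ be the flow with data $u(0)+w_L(0)$. The sum $u+w_L$ solves the Euler equations with the force $u\cdot\nabla w_L+w_L\cdot\nabla u$. This force tends to zero in $L^1(0,T;L^2)$ as $L\to\infty$. By \eqref{L2}, for every $T$,
\begin{equation}\label{glue}
u^L\to u\quad\text{and}\quad u^L(t,\cdot+Le_1)\to w\qquad\text{in }C([0,T];L^2_{\rm loc}).
\end{equation}
We also use that $\theta w(\theta t,x)$ is an Euler flow for every $\theta>0$.

\smallskip
\emph{Part (a).} Take $\alpha=1$. Let $k_j\to\infty$ so slowly that, for all $j\ge j_0$,
\[
C_{k_j}\le j^{1/8},\qquad \gamma_{k_j}\ge j^{-1/8},\qquad T_{k_j}\le j.
\]
Put $\theta_j=j^{-3/2}$. Apply Lemma \ref{lem-window} with $k=k_j$ and $T=\theta_j2^j$, and rescale the result by $\theta_j$. After increasing $j_0$, we obtain flows $w^j$ with data in $\X$ such that $\|w^j(0)\|_{H^{k_j}}\le j^{-11/8}$ and
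\[
[\curl w^j(t)]_1>G_j:=\theta_j\exp\big(2^jj^{-13/8}\big)\ge\exp(t/\log^2t)\quad\text{on }I_j=[2^{j-1},2^j].
\]
Let $R_j,\eps_j$ be given by (S). By \eqref{glue}, we can choose $L_{j_0},L_{j_0+1},\dots$ in turn so that the flow $u^j$ with data $\sum_{i=j_0}^jw^i(0,\cdot-L_ie_1)$ satisfies the finitely many strict inequalities
\[
\sup_{t\in I_i}\|u^j(t,\cdot+L_ie_1)-w^i(t)\|_{L^2(|x|<R_i)}<\eps_i,\qquad j_0\le i\le j.
\]
These data converge in every $H^k$ to some $u_0\in\X$. By \eqref{L2}, the flow with data $u_0$ satisfies the same inequalities, in non-strict form, for all $i\ge j_0$. Part (a) follows from (S).

\smallskip
\emph{Part (b).} Let $O_n$ be the set of $u_0\in\X$ such that $[\omega(t)]_{1/n}>ne^{\varphi(t)}$ for some $t>n$. It is open by \eqref{L2} and lower semicontinuity.

To see that it is dense, fix $u_0\in\X$, $k\ge3$ and $\theta>0$. Rescale by $\theta$ the flow of Lemma \ref{lem-window} with $\alpha=1/n$. The resulting flow $w$ satisfies $\|w(0)\|_{H^k}\le\theta C_k$. At $t=T/\theta$ it also satisfies
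\[
[\curl w(t)]_{1/n}>\theta e^{\gamma_k\theta t}>ne^{\varphi(t)},
\]
provided that $T$ is large. By \eqref{glue} and (S), $u_0+w_L(0)\in O_n$ for large $L$. Since $k$ and $\theta$ are arbitrary, $O_n$ is dense.

By Baire's theorem, $\bigcap_nO_n$ is a dense $G_\delta$ set. Part (b) holds on this set, because $[\omega]_{1/n}\le[\omega]_\alpha+2\|\omega\|_{L^\infty}$ for $n\ge1/\alpha$ and $\|\omega\|_{L^\infty}$ is conserved. Theorem \ref{thm-plane} is proved.

\appendix
\section*{Appendix: Proof of Theorem \ref{thm-abstract}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The field $V$ is Lipschitz and divergence free, so $A_0$ generates a strongly continuous group of isometries of $Y$. The operator $\B$ maps $Y$ boundedly into $L^\infty\cap C^{1/2}$, and $\nabla\omega_*$ has compact support. Hence $K$ is compact.

A compact perturbation does not change the essential growth bound of a semigroup. Moreover, if the growth bound exceeds the essential growth bound, then it is the real part of an eigenvalue of the generator. For both facts, see \cite[Section IV.2]{EN}. Under our hypothesis, it follows that $\|e^{tA}\|\le C_1e^{\eta t/2}$ for $t\ge0$. Fix $\tau>0$ so large that
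\begin{equation}\label{tau}
1+C_1\|K\|\tau e^{\eta\tau/2}<e^{\eta\tau}.
\end{equation}

The perturbation solves $\zeta_t+(V+\B\zeta)\cdot\nabla\zeta=K\zeta$. Transport by $V+\B\zeta$ also preserves the norm of $Y$, so
\begin{equation}\label{duhamel}
\|\zeta(t)\|_Y\le\|\zeta(0)\|_Y+\int_0^t\|K\zeta(s)\|_Y\,ds,\qquad \|\zeta(t)\|_Y\le e^{\|K\|t}\|\zeta(0)\|_Y.
\end{equation}
We claim that there is $\eps_0>0$ such that
\begin{equation}\label{step}
\|\zeta(0)\|_Y\le\eps_0\quad\Longrightarrow\quad\|\zeta(\tau)\|_Y\le e^{\eta\tau}\|\zeta(0)\|_Y.
\end{equation}
Otherwise there are solutions $\zeta_n$ with $\eps_n:=\|\zeta_n(0)\|_Y\to0$ such that $g_n=\zeta_n/\eps_n$ satisfies $\|g_n(\tau)\|_Y>e^{\eta\tau}$. By \eqref{duhamel}, the $g_n$ are bounded in $Y$ on $[0,\tau]$. They solve
\[
\partial_tg_n+\nabla\cdot\big((V+\eps_n\B g_n)g_n\big)=Kg_n,
\]
so they are equicontinuous in time as distributions. Since $Y$ is reflexive, a subsequence converges weakly in $Y$, for every $t\in[0,\tau]$, to a weakly continuous solution $g$ of $g_t+V\cdot\nabla g=Kg$. Such solutions are unique because $V$ is Lipschitz. Thus $g(t)=e^{tA}g(0)$, and $\|g(0)\|_Y\le1$.

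By compactness, $Kg_n(t)\to Kg(t)$ in norm for every $t$. The first inequality in \eqref{duhamel} and dominated convergence give
\[
\limsup_{n\to\infty}\|g_n(\tau)\|_Y\le1+\int_0^\tau\|Ke^{tA}g(0)\|_Y\,dt\le1+C_1\|K\|\tau e^{\eta\tau/2}.
\]
This contradicts \eqref{tau} and proves \eqref{step}.

If $e^{\eta t}\|\zeta(0)\|_Y\le\eps_0$, then \eqref{step} can be applied successively on each interval $[j\tau,(j+1)\tau]$ contained in $[0,t]$. On the remaining interval we use \eqref{duhamel}. This gives the theorem with $C=e^{\|K\|\tau}$. \qed

\end{document}
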